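\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}\newcommand{\cW}{\mathcal W}\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}\newcommand{\cD}{\mathcal D}\newcommand{\PC}{\mathcal{PC}}
\newcommand{\bK}{\mathbf K}\newcommand{\kk}{\mathfrak K_2}\newcommand{\vv}{\mathfrak v}
\newcommand{\sa}{\mathsf a}\newcommand{\sbb}{\mathsf b}\newcommand{\pp}{\mathsf p}
\newcommand{\ip}[1]{\langle #1\rangle}\newcommand{\cell}{{\rm cell}}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}

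\begin{document}
\title[Edge states beyond the no-fold condition]{Honeycomb operators beyond the spectral no-fold condition: Resonances, Absence of Edge States and Radiation Rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $-\nabla\cdot A(x)\nabla$, or $-\Delta+V(x)$, describe a honeycomb medium with a Dirac point, and perturb it along a rational edge by a domain wall of strength $\delta$ and width $1/\delta$. Edge states are known to bifurcate from the Dirac point under the spectral no-fold condition. We determine what happens without this condition.
a) With no assumption on the rest of the band structure, each eigenvalue of the effective Dirac operator seeds a resonance. Its width is $O(\delta^\infty)$, and is exponentially small for analytic walls.
b) For generic data and all small $\delta$, no edge state near the Dirac energy is embedded in the essential spectrum.
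c) If the other bands cross the Dirac energy simply and transversally, the resonance is unique. For analytic walls we then find the optimal exponent of its width, and for a family of walls the leading asymptotics.
Results a) and b) settle a conjecture of Fefferman, Lee-Thorp and Weinstein.
\end{abstract}
\maketitle

\section{Introduction and Summary of Results}

\subsection{Introduction}
A medium with the symmetries of graphene can guide waves along a line defect. One starts from a Dirac point of the bulk and adds a symmetry-breaking perturbation whose sign changes across the defect. Fefferman, Lee-Thorp and Weinstein \cite{FLW} proved that this produces edge states of Schr\"odinger operators. Lee-Thorp, Weinstein and Zhu \cite[\S6.4]{LWZ} obtained the corresponding theorem for the divergence form operators of photonics.

Both theorems assume the \emph{spectral no-fold condition}: at the given parallel quasi-momentum, the only Bloch waves with the Dirac energy $E_D$ are those of the Dirac point. The condition fails in simple cases, for instance for the zigzag edge in one of the two low-contrast regimes. It is conjectured in \cite[\S1.4]{FLW} that its failure leaves long-lived metastable states, but no protected edge states.

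In this paper we prove the conjecture and estimate the lifetime of the metastable states. The operators are
\begin{equation}\label{model}
\cL^\delta=\cL+\cW[\delta\eta(\delta y)],\qquad \cL=-\nabla\cdot A\nabla+V,\qquad \cW[q]=-\nabla\cdot qB\nabla+qW .
\end{equation}
Here $y$ is the coordinate transverse to the edge, $\eta$ is a domain wall, and $A,V,B,W$ are periodic. Two models are treated together.

\medskip\noindent\textbf{Model M (Maxwell, \cite{LWZ}):} $V=W=0$.

\smallskip\noindent\textbf{Model S (Schr\"odinger, \cite{FLW}):} $A=I$ and $B=0$.

\subsection{Main results}
Let $z_0$ be a gap eigenvalue of the effective Dirac operator. For every domain wall one may take $z_0=0$.

\begin{enumerate}
\item[(a)] \emph{Metastable edge states (Theorem \ref{thmA}).} For every rational edge and all small $\delta$, the operator $\cL^\delta$ has a resonance or eigenvalue
\[
E^\delta=E_D+\delta z_0+O(\delta^2),\qquad \Im E^\delta=O(\delta^\infty).
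\]
If $\eta$ is analytic, then $\Im E^\delta=O(e^{-c/\delta})$. The other bands may meet the level $E_D$ with any multiplicity and any order of tangency.

\item[(b)] \emph{Absence of edge states (Theorem \ref{thmB} and Corollary \ref{corB}).} For generic $\cW$ and $\eta$, and every small $\delta$, there is no embedded eigenvalue in a fixed neighborhood of $E_D$. If some band passes through the level $E_D$, there is therefore no edge state in that neighborhood. This proviso cannot be dropped: along armchair edges a second Dirac point violates the no-fold condition, yet edge states can exist \cite{DW}.

\item[(c)] \emph{Radiation rates (Theorem \ref{thmC} and Proposition \ref{positive}).} Suppose that the other crossings are simple and transversal, and that the nearest is at distance $\lambda_*$ from the Dirac point. Then the resonance is unique, and the resonant state is close to the profile found in \cite{FLW,LWZ}. If $\eta$ is holomorphic for $|\Im\zeta|<a$, then $|\Im E^\delta|\le e^{-(2a\lambda_*-o(1))/\delta}$. The exponent is optimal: for an explicit family of walls,
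\[
\Im E^\delta=-(\Gamma+o(1))\,\delta^2e^{-2a\lambda_*/\delta},
\]
where $\Gamma$ is explicit, and positive for an open set of perturbations $\cW$.
\end{enumerate}

The parallel quasi-momentum is that of the Dirac point throughout. For $\eta=\tanh$ we obtain the upper bound in (c), with $a=\pi/2$, but not an asymptotic formula.

\subsection{Relation to earlier rigorous work}
Approximate edge states of every finite order appear in \cite{FLW,LWZ,D}, and their construction needs no gap. Under the no-fold condition, Drouot \cite{D} described the edge states seeded by all Dirac eigenvalues, and he listed the conjecture as an open problem. Drouot and Weinstein \cite{DW} allowed the second Dirac point, but no other fold, and so reached all rational edges. The recent work \cite{AW} on irrational edges also assumes a no-fold condition.

The closest result is that of Qiu and Zhang \cite{QZ}. They consider a reflection-symmetric waveguide with a sharp interface and exactly two additional transversal crossings. They construct a mode with $\Im E\le0$, which is a resonance or an embedded eigenvalue according to whether certain couplings vanish. Their theorem leaves this alternative open, and it concerns neither domain walls nor degenerate folds.

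Several of our tools are classical. We use weighted spaces on cylinders as in \cite{KM}, Levinson-type asymptotics for recursions \cite{BL}, and Neishtadt's iteration \cite{N}. The passage from quasimodes to resonances follows the idea of Tang and Zworski \cite{TZ}, adapted here to branch points. Section \ref{secB} combines the Fermi golden rule, as in \cite{AHS}, with a transversality argument in the spirit of \cite{U}. The use of a complex shift and periodicity in Section \ref{secC} comes from Lazutkin's work on separatrices \cite{GL}.

\subsection{Outline}
Section \ref{secP} states the hypotheses. Section \ref{secR} reduces the equation $\cL^\delta u=Eu$ exactly to a slowly varying recursion in a finite-dimensional space. Sections \ref{secA}, \ref{secB} and \ref{secC} prove (a), (b) and (c). Appendix \ref{app} gives media to which all three results apply.

\subsection{Notation and conventions}
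\begin{enumerate}
\item The edge is $\R\vv_1$, where $\vv_1,\vv_2$ is a basis of the triangular lattice. The dual vector $\kk$ satisfies $\kk\cdot\vv_1=0$ and $\kk\cdot\vv_2=2\pi$. We write $x=s\vv_1+\frac y{2\pi}\vv_2$, so that $y=\kk\cdot x$.
\item $\bK$ is a vertex of the Brillouin zone. The spaces $L^2$ and $H^k$ consist of functions with $u(x+\vv_1)=e^{i\bK\cdot\vv_1}u(x)$, and the measure is $ds\,dy$ on $[0,1]\times\R$. The product $\ip{\cdot,\cdot}$ is antilinear in its first slot.
\item The $n$-th cell is $\{2\pi n\le y\le 2\pi(n+1)\}$, and $\ip{v,u}_\cell$ is the mean of $\bar vu$ over a cell.
\item $(Tu)(x)=e^{-i\bK\cdot\vv_2}u(x+\vv_2)$ and $(\PC u)(x)=\overline{u(-x)}$.
\item $h=2\pi\delta$, $\ip y=(1+y^2)^{1/2}$, and $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices. The constants $c,C>0$ do not depend on $\delta$ or $n$.
\end{enumerate}

\section{Preliminaries}\label{secP}

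\subsection{Hypotheses}
The coefficients $A,V,B,W$ are smooth and lattice periodic. We assume the following throughout.
\begin{enumerate}
\item[(H1)] $A$ is Hermitian and positive definite with $\overline{A(-x)}=A(x)$, and $V$ is real and even. The pair $(\bK,E_D)$ is a Dirac point. That is, the $\bK$-pseudo-periodic null space of $\cL-E_D$ has an orthonormal basis $\Phi_1$, $\Phi_2=\PC\Phi_1$, and
\[
\big(\ip{\Phi_i,\kk\cdot\mathscr A\Phi_j}_\cell\big)_{i,j}=\upsilon\sigma_1,\qquad \upsilon>0,\qquad \mathscr A=A\tfrac1i\nabla+\tfrac1i\nabla\cdot A .
\]
\item[(H2)] $\cW$ is \emph{admissible}: $B$ is Hermitian with $\overline{B(-x)}=-B(x)$, and $W$ is real and odd. Moreover $\vartheta=\ip{\Phi_1,\cW[1]\Phi_1}_\cell\neq0$.
\item[(H3)] $\eta$ is real and smooth. For some $\gamma>0$, the function $\eta\mp1$ and each of its derivatives is $O(e^{-\gamma|\zeta|})$ as $\zeta\to\pm\infty$.
\end{enumerate}
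After a choice of phase, (H1) holds at the Dirac points of \cite{FW} and \cite[\S4]{LWZ}. By (H2), the matrix of $\cW[1]$ in the basis $\Phi_1,\Phi_2$ is $\vartheta\sigma_3$ \cite[\S5.1]{LWZ}.

We call $\eta$ \emph{analytic of width $a$} if it is holomorphic for $|\Im\zeta|<a$ and (H3) holds uniformly on closed substrips. A quantity is \emph{negligible} if it is $O(\delta^\infty)$ and, when $\eta$ is analytic, $O(e^{-c/\delta})$.

We set
\[
g_{v,u}(y)=\int_0^1\big(\overline{\nabla v}\cdot B\nabla u+W\bar vu\big)\,ds,\qquad\text{so that}\qquad \ip{v,\cW[q]u}=\int q\,g_{v,u}\,dy .
\]
If $u$ and $v$ are $\PC$-invariant, then
\begin{equation}\label{odd}
g_{v,u}(-y)=-\overline{g_{v,u}(y)} .
\end{equation}

\subsection{The effective Dirac operator}
Let $\cD=-i\upsilon\sigma_1\partial_\zeta+\vartheta\eta\sigma_3$. The equation $\cD\alpha=z\alpha$ reads
\begin{equation}\label{ode}
\alpha'=\Lambda(\eta(\zeta),z)\alpha,\qquad \Lambda(m,z)=\tfrac i\upsilon\sigma_1(z-m\vartheta\sigma_3).
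\end{equation}
Fix an eigenvalue $z_0\in(-|\vartheta|,|\vartheta|)$ with normalized eigenfunction $\alpha_\star$. Zero is always an eigenvalue, with
\begin{equation}\label{zero}
\alpha_\star(\zeta)=\alpha_\star(0)\exp\Big(-\frac{|\vartheta|}\upsilon\int_0^\zeta\eta\Big),\qquad \sigma_2\alpha_\star(0)=\operatorname{sgn}(\vartheta)\,\alpha_\star(0).
\end{equation}
We write $\alpha\cdot\Phi=\alpha_1\Phi_1+\alpha_2\Phi_2$.

\subsection{Folds and resonances}
Let $E_1(\lambda)\le E_2(\lambda)\le\cdots$ be the Bloch eigenvalues of $\cL$ at $\bK+\lambda\kk$, for $\lambda\in\R/\Z$. A \emph{Fermi point} is a value of $\lambda$ at which some $E_b(\lambda)$ equals $E_D$. The no-fold condition says that $0$ is the only one.

\begin{definition}
The fold is \emph{open} if some $E_b-E_D$ takes both signs. It is \emph{regular} if there are nonzero Fermi points $\lambda_1,\dots,\lambda_J\in(-\frac12,\frac12]$, $J\ge1$, and at each nonzero Fermi point $E_D$ is a simple eigenvalue with slope $v_j=E_b'(\lambda_j)\ne0$. In that case $\Phi^j$ is the normalized Bloch mode, $\omega_j=e^{2\pi i\lambda_j}$ and $\lambda_*=\min|\lambda_j|$.
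\end{definition}

A regular fold is open. The essential spectrum of $\cL^\delta$ is the union of the spectra of $\cL_\pm=\cL\pm\delta\cW[1]$. These two spectra coincide, because $\PC$ conjugates $\cL_+$ to $\cL_-$.

Let $R(E)=(\cL^\delta-E)^{-1}$ for $\Im E>0$, viewed as a map from $L^2_{\rm comp}$ to $H^1_{\rm loc}$. Its continuation may branch at thresholds, so we use a local uniformizing variable.

\begin{definition}
Let $E_c\in\R$, $\rho>0$ and $p\in\mathbb N$. Suppose that $R(E_c+\rho w^p)$ continues meromorphically from the sector $0<\arg w<\pi/p$ to the disc $|w|<1$. If $w$ is a pole, then $E_c+\rho w^p$ is a \emph{resonance}.
\end{definition}

The range of the leading Laurent coefficient at a resonance $E$ consists of $H^2_{\rm loc}$ solutions of $\cL^\delta\Psi=E\Psi$, the resonant states. If $p=1$, then $\Im E\le0$, and a real resonance is an eigenvalue.

\section{Reduction to a finite-dimensional recursion}\label{secR}

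For $q\in L^\infty(\R;\C)$ and $E\in\C$, put
\[
P=\cL+\cW[q]-E=P_0+Q,\qquad P_0=\cL-E_D,\qquad |Q|=\|q\|_\infty+|E-E_D| .
\]
Let $X_t=e^{t\ip y}H^1$ and $X_t'=e^{t\ip y}H^{-1}$. Then $Q:X_t\to X_t'$ has norm $O(|Q|)$. Fix a smooth nondecreasing $\chi(y)$ that equals $0$ for $y\le0$ and $1$ for $y\ge2\pi$, and let $\chi_n=\chi(\cdot-2\pi n)$.

\subsection{The transfer matrix}
The Bloch fibers of $P_0$ at $\bK+\lambda\kk$ form a holomorphic Fredholm family in $\lambda\in\C$. By (H1) they are invertible for small real $\lambda\ne0$, so they are invertible off a discrete set. Hence there are finitely many Fermi points, and for some $\beta>0$ the fibers are invertible when $0<|\Im\lambda|\le2\beta$.

By the Floquet--Bloch transform, $P_0:e^{\pm ty}H^1\to e^{\pm ty}H^{-1}$ has a bounded inverse $G_\pm^0$ for $0<t\le2\beta$. By Cauchy's theorem it does not depend on $t$. From now on $|Q|\le\epsilon_0$, with $\epsilon_0$ small. A Neumann series then gives the inverses $G_\pm$ of $P$ for $t=\beta$.

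Suppose that $u\in X_\beta$ and $Pu=0$, and let $f=[P,\chi]u$. Then $\chi u=G_+f$ and $(1-\chi)u=-G_-f$, so
\begin{equation}\label{rep}
u=(G_+-G_-)[P,\chi]u .
\end{equation}
The same holds for $P_0$ in $X_t$ when $0<t\le2\beta$. The operator $[P_0,\chi]$ is compact from $X_t$ to $H^{-1}$. Therefore the kernel $\cN$ of $P_0$ in $X_t$ has finite dimension $N$ and is independent of $t$. Its elements are determined by their restrictions to cell $0$. Let $\pp$ be the projection onto $\cN$ that is orthogonal in $L^2$ of that cell, and define
\[
G=(1-\pp)\big(G^0_+\chi+G^0_-(1-\chi)\big),\qquad S[q,E]=(I+GQ)^{-1}\big|_{\cN},\qquad M[q,E]=\pp\,T\,S[q,E].
\]
Thus $G:X_t'\to X_t$ satisfies $P_0G=I$ and $\pp G=0$. Put $M^0=M[0,E_D]=T|_\cN$.

\begin{proposition}\label{transfer}
The maps $S:\cN\to X_\beta$ and $M:\cN\to\cN$ are holomorphic in $(q,E)$, and
\begin{equation}\label{lip}
\|S[q,E]-S[\tilde q,E]\|_{\cN\to X_{2\beta}}+|M[q,E]-M[\tilde q,E]|\le C\sup_y e^{-\beta|y|}|q-\tilde q| .
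\end{equation}
Let $q_n=q(\cdot+2\pi n)$ and $M_n=M[q_n,E]$. The map $u\mapsto \sa_n=\pp T^nu$ is a bijection from the kernel of $P$ in $X_\beta$ onto the solutions of
\begin{equation}\label{rec}
\sa_{n+1}=M_n\sa_n,\qquad n\in\Z .
\end{equation}
Moreover $T^nu=S[q_n,E]\sa_n$, so the $H^1$ norm of $u$ on cell $n$ is comparable to $|\sa_n|$.
\end{proposition}

\begin{proof}
We have $Pu=0$ if and only if $u+GQu\in\cN$, and then $u+GQu=\pp u$. So $S$ maps $\cN$ isomorphically onto the kernel, with inverse $\pp$. Apply this to $T^nu$, which solves the equation with $q_n$ in place of $q$. The matrices $M_n$ are close to $M^0$ and hence invertible, so both $u$ and $(\sa_n)$ are determined by $\sa_0$. Finally, \eqref{lip} follows from the resolvent identity, since $\cW[q-\tilde q]:X_\beta\to X'_{2\beta}$ is bounded by its right side.
\end{proof}

For $q=\delta\eta(\delta y)$ and $M_\pm=M[\pm\delta,E]$, the bound \eqref{lip} gives
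\begin{equation}\label{ends}
|M_n-M_\pm|\le C\delta e^{-\gamma h|n|},\qquad \pm n\ge0 .
\end{equation}

\subsection{Flux and the resolvent}
Define the flux $\cF_n(v,u)=i\ip{v,[P,\chi_n]u}$. With $\theta=\chi_m-\chi_n$, Green's identity reads
\begin{equation}\label{green}
\cF_m(v,u)-\cF_n(v,u)=i\ip{P^*v,\theta u}-i\ip{\theta v,Pu}.
\end{equation}
If $q$ is real and $Pu=0$, it follows that
\begin{equation}\label{balance}
\cF_m(u,u)-\cF_n(u,u)=2\Im E\int\theta|u|^2 .
\end{equation}

\begin{proposition}\label{flux}
Let $q$ be real.
\begin{enumerate}
\item If $E$ is real, then $\cF=\cF_n$ is a nondegenerate Hermitian form on the kernel of $P$ in $X_\beta$, independent of $n$.
\item If $q$ is constant, every eigenvalue $\mu$ of $M$ satisfies $|\Im E|\le C\big|1-|\mu|\big|$.
\item Let $\Im E>0$, and let $\mathcal S^\pm$ be the set of $\sa_0$ for which the solution of \eqref{rec} is square summable at $\pm\infty$. Then $\cN=\mathcal S^+\oplus\mathcal S^-$. The projection $\Pi$ onto $\mathcal S^-$ along $\mathcal S^+$ satisfies $|\Pi|\le C/\Im E$, and on $L^2_{\rm comp}$
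\begin{equation}\label{res}
P^{-1}=G_+-S\,\Pi\,\pp\,(G_+-G_-).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Independence of $n$ follows from \eqref{green}. For a test function $\varphi$, the function $v=(G_--G_+)\varphi$ lies in the kernel. Since $G_+^*=G_-$, formula \eqref{rep} gives $\ip{\varphi,u}=-i\cF(v,u)$. So $\cF$ is nondegenerate.

(2) If $Tu=\mu u$, then $\cF_1(u,u)=|\mu|^2\cF_0(u,u)$. Now use \eqref{balance}.

(3) Let $u$ be in the kernel and $f=[P,\chi]u$. Then
\[
u=(\chi u-P^{-1}f)+\big((1-\chi)u+P^{-1}f\big),
\]
and the two terms are solutions that are square integrable at $-\infty$ and at $+\infty$, respectively. The sum $\mathcal S^++\mathcal S^-$ is direct by self-adjointness, and $\|P^{-1}\|_{H^{-1}\to H^1}\le C/\Im E$ gives the bound. The right side of \eqref{res} produces a solution that is square integrable at $-\infty$. It also equals $G_-+S(1-\Pi)\pp(G_+-G_-)$, so that solution is square integrable at $+\infty$.
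\end{proof}

For constant real $q$ and real $E$, the matrix $M$ preserves $\cF$. Its spectrum is therefore symmetric under $\mu\mapsto1/\bar\mu$, and the generalized eigenspaces of $\mu$ and $\mu'$ are $\cF$-orthogonal unless $\bar\mu\mu'=1$. For Bloch modes with the same multiplier $e^{2\pi i\lambda}$, $\lambda\in\R$, the flux is the same for every step function $\chi$. Averaging over the translates of $\chi$ gives
\begin{equation}\label{velocity}
\cF(\Phi',\Phi)=\ip{\Phi',\kk\cdot\mathscr A\Phi}_\cell ,
\end{equation}
with $A+qB$ in place of $A$. For a simple normalized mode, $\cF(\Phi,\Phi)$ is thus the slope of its band.

\begin{proposition}\label{first}
There is an $M^0$-invariant splitting $\cN=\cN_D\oplus\cN_F$ with $\cN_D=\operatorname{span}\{\Phi_1,\Phi_2\}$, such that $M^0=I\oplus M_F$ and $I-M_F$ is invertible. For constants $m,z$, the $\cN_D$-diagonal block of $M[\delta m,E_D+\delta z]$ is
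\[
I+h\Lambda(m,z)+O\big(\delta^2(|m|+|z|)^2\big).
\]
If the fold is regular, the $\Phi^j$ form a basis of $\cN_F$, and the corresponding diagonal entries are $\omega_j(1+ihz/v_j)$, with the same error.
\end{proposition}

\begin{proof}
The eigenvectors of $M^0$ are the Bloch modes at the Fermi points. Suppose that $\Phi=(M^0-\omega)w$ is an eigenvector with eigenvalue $\omega$. Then $\cF(\Phi',\Phi)=0$ for every eigenvector $\Phi'$ with that eigenvalue. By \eqref{velocity} this is impossible for $\omega=1$, and for $\omega=\omega_j$ in the regular case. So there are no Jordan blocks at these eigenvalues.

The first-order term of $M$ is $\delta M^1$, where $M^1\Phi=\pp Tw$, $w=-GF$ and $F=(m\cW[1]-z)\Phi$. Let $\Phi,\Phi'$ be Bloch modes with multiplier $\omega$. Then $(T-\omega)w\in\cN$ and $\pp w=0$, so $M^1\Phi=(T-\omega)w$. By \eqref{green} for $P_0$,
\[
\cF(\Phi',M^1\Phi)=\omega(\cF_1-\cF_0)(\Phi',w)=-2\pi i\,\omega\ip{\Phi',F}_\cell .
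\]
On $\cN_D$ this says $\upsilon\sigma_1M^1=2\pi i(z-m\vartheta\sigma_3)$. Each $\Phi^j$ is $\PC$-invariant up to a phase. So $\ip{\Phi^j,\cW[1]\Phi^j}_\cell$ is both real and, by \eqref{odd}, imaginary, and it vanishes. This gives the last claim.
\end{proof}

\subsection{Two lemmas on recursions}
The first lemma describes solutions near $+\infty$. It applies at $-\infty$ after reversing the recursion. The \emph{stable subspace} of a matrix is its spectral subspace for $|\mu|<1$.

\begin{lemma}\label{jost}
Assume \eqref{ends}. Let $r'<1<r$ with $r/r'\le e^{\gamma h/2}$, and suppose that $|(\mu-M_+)^{-1}|\le L$ on the circles $|\mu|=r$ and $|\mu|=r'$, where $L\ge1$. Let $\mathsf P$ be the spectral projection of $M_+$ for $|\mu|<r$. There is a linear bijection $\mathsf J$ from $\operatorname{Ran}\mathsf P$ onto the data $\sa_0$ of the solutions with $\sa_n=O(r^n)$, and
\[
(h/L)^{C/h}|b|\le|\mathsf Jb|\le(L/h)^{C/h}|b| .
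\]
The solution is square summable at $+\infty$ exactly when $b$ lies in the stable subspace of $M_+$, and it then decays exponentially. The map $\mathsf J\mathsf P$ is holomorphic in $E$ wherever the hypotheses hold.
\end{lemma}

\begin{proof}
Let $\mathsf G_k=\frac1{2\pi i}\oint_{|\mu|=r'}\mu^{k-1}(\mu-M_+)^{-1}d\mu$. Then $|\mathsf G_k|\le L(r')^k$ and $\mathsf G_{k+1}-M_+\mathsf G_k=\delta_{k0}I$. The solutions that are $O(r^n)$ are therefore the solutions of
\[
\sa_n=M_+^{n-n_0}b+\sum_{k\ge n_0}\mathsf G_{n-k}(M_k-M_+)\sa_k,\qquad n\ge n_0,\quad b\in\operatorname{Ran}\mathsf P .
\]
Use the norm $\|\sa\|=\sup_{n\ge n_0}r^{n_0-n}|\sa_n|$. The first term has norm at most $2L|b|$. The sum is at most $CLh^{-1}e^{-\gamma hn_0}(r')^{n-n_0}\|\sa\|$. Choose $n_0\approx Ch^{-1}\log(L/h)$ so that this coefficient is at most $1/(8L)$. There is then a unique solution, and
\[
|\sa_n-M_+^{n-n_0}b|\le\tfrac12(r')^{n-n_0}|b| .
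\]
Returning from $n_0$ to $0$ changes norms by a factor between $C^{-n_0}$ and $C^{n_0}$. All claims follow.
\end{proof}

The second lemma compares a recursion with the Dirac equation. Let $\zeta_n=\zeta_0+nh$, where either $\zeta_0=0$, or $\eta$ is analytic and $\zeta_0$ lies in its strip with $|\Re\zeta_0|\le2h$. Let $U_n$ be the propagator of \eqref{ode} from $\zeta_n$ to $\zeta_{n+1}$. Fix $\nu\in[\delta,\delta^{1/2}]$ and put
\[
d_n=\delta^2+\nu\ip n^{-3/2}.
\]
For $\sbb_n=(\alpha_n,\xi_n)\in\C^2\times\C^J$, with $J\ge0$, consider
\begin{equation}\label{sys}
\sbb_{n+1}=\big(\tilde U_n\oplus\operatorname{diag}(\mu_{j,n})+\mathcal K_n\big)\sbb_n .
\end{equation}
We assume that the coefficients are holomorphic in $z$ near $z_0$, and that
\begin{equation}\label{syshyp}
|\tilde U_n-U_n|+|\mu_{j,n}-\omega_j(1+ihz/v_j)|+e^{\gamma h|n|}|\mathcal K_n|\le Cd_n .
\end{equation}
Fix a small $\kappa\in(0,\gamma/4)$ and let $\|\sbb\|=\sup_n(e^{\kappa h|n|}|\alpha_n|+e^{-\kappa h|n|}|\xi_n|)$. Channel $j$ has its \emph{outgoing end} at $\operatorname{sgn}(v_j)\infty$ and its \emph{incoming end} on the other side. We call $\sbb$ \emph{outgoing} if $\|\sbb\|<\infty$ and each $\xi^j_n$ is $O(e^{-\kappa h|n|})$ at its incoming end. A \emph{solution with jump} is a pair of solutions, on $n\ge0$ and on $n\le0$, whose values at $n=0$ have a prescribed difference.

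\begin{lemma}\label{env}
There is $r>0$ such that, for small $\delta$, exactly one $z^\delta$ with $|z^\delta-z_0|<r$ admits a nonzero outgoing solution of \eqref{sys}. This solution is unique up to a scalar, and with a suitable normalization
\[
|z^\delta-z_0|+\|\sbb-(\alpha_\star(\zeta_n),0)\|\le C\nu .
\]
For the other $z$ in the disc, every jump has a unique outgoing solution. It is meromorphic in $z$, with at most a simple pole at $z^\delta$.

These objects are locally holomorphic in $\zeta_0$ if the coefficients are. The constants are uniform on any strip on which $\eta$ has bounded $L^1$ norm on horizontal unit segments and (H3) holds uniformly for $|\Re\zeta|\ge1$.
\end{lemma}

\begin{proof}
For $z$ near $z_0$, the limits $\Lambda(\pm1,z)$ each have one eigenvalue on either side of the imaginary axis. So \eqref{ode} has solutions $\alpha^\pm(\zeta,z)$ decaying at $\pm\infty$ and holomorphic in $z$, and it has an exponential dichotomy on each half line \cite{Co}. We take $2\kappa$ below the rate of the dichotomies. The Wronskian $D(z)=\det(\alpha^+,\alpha^-)$ is independent of $\zeta$. Its zero at $z_0$ is simple, since $D'(z_0)$ is a nonzero multiple of $\|\alpha_\star\|_{L^2}^2$.

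Write \eqref{sys} as $\alpha_{n+1}=U_n\alpha_n+F_n$ and $\xi^j_{n+1}=\mu_{j,n}\xi_n^j+F^j_n$. Then
\[
|F_n|\le Cd_ne^{-\kappa h|n|}\|\sbb\|,\qquad |F_n^j|\le Cd_ne^{-3\kappa h|n|}\|\sbb\| .
\]
If $r$ is small, a product of $k$ consecutive factors $\mu_{j,n}$, and its inverse, is at most $Ce^{\kappa hk/2}$. So the outgoing condition says that $\xi^j$ is given by Duhamel's formula from the incoming end, with the prescribed jump added at $n=0$. On the two half lines, the decaying solutions of the equation for $\alpha$ are
\[
\alpha_n=s_\pm\alpha^\pm(\zeta_n,z)+\sum_k\mathsf G^\pm_{n,k}F_k,\qquad |\mathsf G^\pm_{n,k}|\le Ce^{-2\kappa h|n-k|},\qquad s_\pm\in\C .
\]
Since $\sum_ke^{-\kappa h|n-k|}d_k=O(\nu)$, these formulas define an affine map of $\sbb$ whose linear part has norm $O(\nu)$. It has a unique fixed point, which is linear in $s_\pm$ and the jump of $\xi$, and holomorphic in the parameters.

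It remains to impose the jump of $\alpha$. This is a linear system for $(s_+,s_-)$ with matrix $(\alpha^+,-\alpha^-)(\zeta_0,z)+O(\nu)$. By Rouch\'e's theorem its determinant has exactly one zero, at distance $O(\nu)$ from $z_0$. The matrix has rank one there, and the lemma follows.
\end{proof}

\section{Metastable edge states}\label{secA}

\begin{theorem}\label{thmA}
Assume only {\rm(H1)--(H3)}. For all small $\delta$ there are a real number $\tilde E^\delta=E_D+\delta z_0+O(\delta^2)$, a unit vector $\psi^\delta\in H^2$ and a negligible $\varepsilon=\varepsilon(\delta)$ with the following properties.
\begin{enumerate}
\item $\psi^\delta=\delta^{1/2}\alpha_\star(\delta y)\cdot\Phi+O_{H^1}(\delta)$ and $\|(\cL^\delta-\tilde E^\delta)\psi^\delta\|\le\varepsilon$.
\item $\cL^\delta$ has a resonance $E^\delta$ such that $|E^\delta-\tilde E^\delta|$ is negligible.
\item If $\tilde E^\delta$ is farther than $\varepsilon$ from the essential spectrum, then $\cL^\delta$ has an eigenvalue within $\varepsilon$ of $\tilde E^\delta$.
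\end{enumerate}
\end{theorem}

Part (1) shows that the state is long-lived. By the spectral theorem, $e^{-it\cL^\delta}\psi^\delta$ stays within $\varepsilon|t|$ of a phase times $\psi^\delta$. In Model M the same holds, up to a constant, for the wave group $e^{-it\sqrt{\cL^\delta}}$. Under the no-fold condition $\cN_F=0$, and the construction below gives an exact eigenfunction.

Part (2) relies on the following proposition, which we prove after the theorem.

\begin{proposition}\label{cont}
For small $\delta$ there is a finite set $\mathcal T_\delta\subset\C$, invariant under conjugation, whose points are at least $\delta^{k_0}$ apart for a fixed $k_0$, with the following property. Let $E_c=E_D+O(\delta)$ be real, let $e^{-1/\delta}\le\rho\le\delta^{N+1}$, and suppose that $\mathcal T_\delta$ has no point in $0<|E-E_c|<\rho$. Put $p=N!$ if $E_c\in\mathcal T_\delta$, and $p=1$ otherwise. Then $R(E_c+\rho w^p)$ continues meromorphically to $|w|<1$.

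Moreover, let $\|f\|\le1$ with $f$ supported in $|y|\le C/\delta$. If $F(w)=\ip{f,R(E_c+\rho w^p)f}$ has no pole in $|w|<1$, then $|F(w)|\le e^{\delta^{-2}}$ for $|w|\le\frac12$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmA}]
\emph{Step 1: decoupling the Dirac block.} Let $E=E_D+\delta z$ with $z$ near $z_0$, and write $M[\delta\eta(\zeta+\delta\,\cdot),E]=M^0+\delta m(\zeta)$. At $\zeta=nh$ this is $M_n$. By Proposition \ref{transfer}, $m$ and all its $\zeta$-derivatives are bounded uniformly in $\delta$. For analytic $\eta$, it is bounded and holomorphic on a strip. Its Dirac block is $m^{DD}=2\pi\Lambda(\eta(\zeta),z)+O(\delta)$, by \eqref{lip} and Proposition \ref{first}.

For a function $X(\zeta):\cN_D\to\cN_F$, define
\[
\tilde U=I+\delta m^{DD}+\delta m^{DF}X,\qquad
\mathcal E(X)=X(\zeta+h)\tilde U(\zeta)-\delta m^{FD}-(M_F+\delta m^{FF})X .
\]
Starting from $X_0=0$, let $X_{k+1}=X_k+Y_k$ with $Y_k=-(I-M_F)^{-1}\mathcal E(X_k)$. Then $\mathcal E(X_{k+1})$ equals $Y_k(\zeta+h)-Y_k(\zeta)$ plus $\delta$ times terms that each contain a factor $Y_k(\zeta)$ or $Y_k(\zeta+h)$. By induction, $\mathcal E(X_k)=O(\delta^{k+1})$ with all its derivatives, and $X_k=X_1+O(\delta^2)$, for each fixed $k\ge1$. Letting $k\to\infty$ slowly as $\delta\to0$ gives $X=O(\delta)$ with $\mathcal E(X)=O(\delta^\infty)$.

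In the analytic case, Cauchy's estimate shows that one step multiplies $\sup|\mathcal E|$ by at most $C\delta(1+1/d)$ if the strip is narrowed by $d$. With $d=4C\delta$ this factor is at most $\frac12$. After $c/\delta$ steps, $X=O(\delta)$ and $\mathcal E(X)=O(e^{-c'/\delta})$. In both cases $X$ is holomorphic in $z$.

\emph{Step 2: the quasimode.} Lemma \ref{env}, with $J=0$, $\zeta_0=0$ and $\nu=\delta$, applies to $\alpha_{n+1}=\tilde U(nh)\alpha_n$. It gives $z=z_0+O(\delta)$ and a solution $\alpha_n=\alpha_\star(nh)+O(\delta e^{-\kappa h|n|})$. The vectors $\sa_n=(\alpha_n,X(nh)\alpha_n)$ satisfy
\[
\sa_{n+1}-M_n\sa_n=(0,\mathcal E(X)(nh)\alpha_n).
\]
Each $u_n=T^{-n}S[q_n,E]\sa_n$ solves $Pu_n=0$. Set $\psi=\sum_n(\chi_n-\chi_{n+1})u_n$. Then
\[
P\psi=\sum_n[P,\chi_n](u_n-u_{n-1}),\qquad T^n(u_n-u_{n-1})=S[q_n,E](\sa_n-M_{n-1}\sa_{n-1}).
\]
So $\|P\psi\|$ is negligible. Also $\psi=\alpha_\star(\delta y)\cdot\Phi+O_{H^1}(\delta^{1/2})$ and $\|\psi\|^2=\delta^{-1}(1+O(\delta))$. By self-adjointness, $\Im E$ is negligible. Take $\tilde E^\delta=\Re E$ and $\psi^\delta=\psi/\|\psi\|$. This proves (1), and (3) follows from the spectral theorem. We may assume that $\varepsilon\ge e^{-1/\delta}$.

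\emph{Step 3: the resonance.} Let $f$ be the restriction of $\psi^\delta$ to $|y|\le C/\delta$, with $C$ so large that $\ip{\psi^\delta,f}\ge\frac12$. At $E_1=\tilde E^\delta+i\varepsilon$,
\[
\tfrac12\le|\ip{(\cL^\delta-\bar E_1)\psi^\delta,R(E_1)f}|\le2\varepsilon\|R(E_1)f\| .
\]
Hence
\begin{equation}\label{big}
\Im\ip{f,R(E_1)f}=\varepsilon\|R(E_1)f\|^2\ge\frac1{16\varepsilon}.
\end{equation}

Let $\rho_1=\varepsilon\delta^{-6}$. If $\mathcal T_\delta$ has no point within $\rho_1$ of $\tilde E^\delta$, take $E_c=\tilde E^\delta$, $p=1$ and $\rho=\rho_1$. Otherwise let $E_c$ be such a point. It is real, because its conjugate is less than $\delta^{k_0}$ away. In this case take $p=N!$ and $\rho=2\rho_1\delta^{-5p}$. In both cases $\rho$ is negligible, Proposition \ref{cont} applies, and $\rho\delta^{5p}\ge\varepsilon/\delta$. Also $E_1$ corresponds to a point of the sector with $|w|\le\delta^5$.

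Suppose that $F$ has no pole in $|w|<1$, and let $H(w)=\rho w^pF(w)$. Then $|H|\le e^{\delta^{-2}}$ for $|w|\le\frac12$. On the ray $\arg w=\pi/2p$ we have $|H|\le1$, since $\|R(E)\|\le1/\Im E$. In the disc $|w|<\frac12$ slit along this ray, the outer circle has harmonic measure at most $C|w|^{1/2}$ at $w$. So $\log|H|\le C\delta^{-2}\delta^{5/2}\le1$ on $|w|=\delta^5$. By the maximum principle, $|F|\le3\delta/\varepsilon$ for $|w|\le\delta^5$. This contradicts \eqref{big}. Thus there is a pole, and it lies within $\rho+\rho_1$ of $\tilde E^\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cont}]
The polynomial $\det(\mu-M_+)\det(\mu-M_-)$ has coefficients that are holomorphic in $(E,\delta)$ near $(E_D,0)$. Let $\Delta(E,\delta)\not\equiv0$ be the discriminant of its square-free part over the ring of germs. Let $\mathcal T_\delta$ consist of the zeros of $\Delta(\cdot,\delta)$ near $E_D$ and their conjugates. By Weierstrass preparation, these points are given by finitely many convergent Puiseux series in $\delta$. Two different series differ by at least $\delta^{k_0}$, which gives the separation.

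Off $\mathcal T_\delta$ the eigenvalues of $M_\pm$ are locally holomorphic in $E$, and a loop around $E_c$ permutes them. By the choice of $p$ they are holomorphic functions of $w$ in $|w|<1$. Let $\mu_1(w),\dots,\mu_N(w)$ be those of $M_+$. By Proposition \ref{flux}(2), none has modulus one on the sector. Define
\[
\mathsf Z(w)=\prod_i(M_+-\mu_i(w)),
\]
where the product is over the indices with $|\mu_i|>1$ on the sector. On the sector, the range of $\mathsf Z$ is the stable subspace of $M_+$.

Choose $r$ and $1/r'$ in $(e^{\gamma h/8},e^{\gamma h/4})$ so that both circles are at distance at least $c\delta$ from the spectrum of $M_+$ at $E=E_c$. Since $\rho\le\delta^{N+1}$, Lemma \ref{jost} applies on the whole disc with $L=C\delta^{-N}$. We have $\mathsf P\mathsf Z=\mathsf Z$ on the sector, and hence everywhere.

Let $w_0=\frac12e^{i\pi/2p}$, and let the columns of $\mathsf B$ be an orthonormal basis of the stable subspace at $w_0$. Put $Y_+=\mathsf J\mathsf Z\mathsf B$, define $Y_-$ in the same way at $-\infty$, and let $Y=(Y_+,Y_-)$. By Proposition \ref{flux}(3), $Y$ is a square matrix. It is holomorphic in $|w|<1$, and on the sector the columns of $Y_\pm$ lie in $\mathcal S^\pm$.

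Write $\Xi$ for any quantity of the form $C\delta^{-1}\log(1/\delta)$. Lemma \ref{jost} gives $|Y|\le e^\Xi$. At $w_0$ we have $\Im E=2^{-p}\rho$. By Proposition \ref{flux}(2), the restriction of $\mathsf Z(w_0)$ to the stable subspace has determinant of modulus at least $(c\rho)^{N^2}$. So $|Y_\pm(w_0)b|\ge e^{-\Xi}|b|$ for all $b$. Since also $|\Pi|\le C/\rho$ at $w_0$, we obtain $|\det Y(w_0)|\ge e^{-\Xi}$.

Thus $\Pi=Y\operatorname{diag}(0,I)Y^{-1}$ continues meromorphically, and so does $R$, by \eqref{res}. Furthermore $F=F_1/\det Y$, where $F_1$ is holomorphic and $|F_1|\le e^\Xi$. By the Poisson--Jensen formula at $w_0$, the mean of $\log^+|1/\det Y|$ over $|w|=\frac34$ is at most $\Xi$. The same then holds for $\log^+|F|$. If $F$ has no pole, this function is subharmonic, so $\log|F|\le\Xi\le\delta^{-2}$ for $|w|\le\frac12$.
\end{proof}

\section{Generic absence of edge states}\label{secB}

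An extra symmetry may decouple an edge state from the radiating modes. We exclude this by a condition on the bulk coefficients alone:
\begin{equation}\tag{G}
g_{v,u}\not\equiv0\quad\text{for all nonzero }u,v\in\cN .
\end{equation}

\begin{proposition}\label{G}
In each of the Models M and S, condition {\rm(G)} holds on an open dense set of admissible $\cW$, in the $C^\infty$ topology.
\end{proposition}

The wall will vary in a separable real Fr\'echet space $\mathcal X$ of smooth functions on which the seminorms $\sup e^{\gamma|\zeta|}|\phi^{(k)}|$ are finite and continuous. We require that, for some interval $I$, every bounded continuous function orthogonal to $\mathcal X$ vanishes on $I$. One example is the space of smooth functions supported in an arbitrarily short compact interval. Another is the closed span of the translates of $e^{-\zeta^2}$ in a weighted space of functions holomorphic on a strip.

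\begin{theorem}\label{thmB}
Assume {\rm(H1)}, {\rm(H2)} and {\rm(G)}, and let $\eta_0$ satisfy {\rm(H3)}. There are $\delta_1,\epsilon_1>0$ and a residual set of $\phi\in\mathcal X$ with the following property. If $\eta=\eta_0+\phi$ and
\begin{equation}\label{window}
0<\delta<\delta_1,\qquad \delta\|\eta\|_\infty+|E-E_D|<\epsilon_1,
\end{equation}
then $E$ is not an eigenvalue of $\cL^\delta$ lying in its essential spectrum.
\end{theorem}

No values of $\delta$ are exceptional, and thresholds are included. If the fold is open, the essential spectrum contains a fixed interval about $E_D$ for small $\delta$, by continuity of the bands. This gives the second half of the conjecture.

\begin{corollary}\label{corB}
Suppose that the fold is open. For an open dense set of $\cW$, a residual set of walls and all small $\delta$, the operator $\cL^\delta$ has no edge state with energy in a fixed neighborhood of $E_D$. In particular, the resonance of Theorem \ref{thmA} is not an eigenvalue.
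\end{corollary}

Both proofs use the following consequence of the implicit function theorem.
\begin{itemize}
\item[$(*)$] Let $f$ be a $C^1$ map from an open subset of $\R^k\times\R^d$ to $\R^{d+1}$ whose derivative in the first variable is onto. Then $f^{-1}(0)$ has dimension $k-1$, so its projection to $\R^k$ has measure zero.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thmB}]
We show that an embedded eigenvalue imposes at least three real conditions, whereas $(\delta,E)$ provides only two parameters.

\emph{Step 1: coupling.} By (G) and compactness, there is $y_0$ such that $\int_{|y|\le y_0}|g_{v,u}|\ge c|v||u|$ on $\cN$. We have $S=I+O(|Q|)$. So if $\epsilon_1$ is small and $u,v$ are nonzero elements of the kernel of $P$ in $X_\beta$, then $g_{v,u}$ does not vanish identically on any interval $|y-2\pi n|\le y_0$. If $\delta_1$ is small, one of these intervals lies in $\delta^{-1}I$.

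\emph{Step 2: three solutions of slow growth.} Let $E$ be an embedded eigenvalue satisfying \eqref{window}, with eigenfunction $\Psi$. By Lemma \ref{jost}, $\Psi$ decays exponentially. Choose a rational $t>0$, small compared with $\beta$ and $\gamma\delta$, such that $\Psi\in X_{-t}$ and $M_\pm$ have no eigenvalue with $0<\big|\log|\mu|\big|\le2\pi t$.

Let $n_\pm$ be the total algebraic multiplicity of the unimodular eigenvalues of $M_\pm$. Since $E$ lies in the spectrum of both $\cL_\pm$, we have $n_\pm\ge1$. Suppose that $n_+=1$. Then a single band of $\cL_+$ takes the value $E$, at a single point of $\R/\Z$. That point is an extremum, so the Bloch mode $\Phi$ has $\cF(\Phi,\Phi)=0$ by \eqref{velocity}. But $\Phi$ is also $\cF$-orthogonal to all other generalized eigenspaces of $M_+$, which contradicts nondegeneracy. Hence $n_+\ge2$, and likewise $n_-\ge2$.

The remaining eigenvalues pair off under $\mu\mapsto1/\bar\mu$. By Lemma \ref{jost} with $r=1/r'=e^{\pi t}$, the solutions that are $O(e^{t|y|/2})$ at $\pm\infty$ form a space of dimension $(N+n_\pm)/2\ge N/2+1$. Both spaces are $\cF$-orthogonal to $\Psi$, as one sees by letting $n\to\pm\infty$ in $\cF_n$. So both lie in one hyperplane, and their intersection has dimension at least $N+2-(N-1)=3$. Thus $P$ has three independent null vectors $v_1,v_2,v_3\in X_t$.

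\emph{Step 3: three real equations.} The operators $\cL_\pm-E$ are invertible on $e^{ty}H^1$ and on $e^{-ty}H^1$. Cutting off near the two ends and using ellipticity, we get
\[
\|u\|_{X_{\pm t}}\le C\big(\|Pu\|_{X'_{\pm t}}+\|u\|_{L^2(|y|\le y_1)}\big)
\]
for some $y_1$, where $C$ and $y_1$ may depend on $\delta$. These two realizations of $P$ are adjoint to each other. So $P:X_{-t}\to X'_{-t}$ is Fredholm, and its cokernel has dimension at least $3$.

Let $Z_{t,m}$ be the set of $\mathbf p=(\phi,\delta,E)$ satisfying \eqref{window} at which $P:X_{-t}\to X'_{-t}$ is Fredholm, with kernel of dimension $m\ge1$ and cokernel of dimension at least $3$. The countably many sets $Z_{t,m}$, with $t\in\mathbb Q\cap(0,\beta)$, contain all embedded eigenvalues.

Fix $\mathbf p_0\in Z_{t,m}$, a nonzero $\Psi$ in the kernel, and independent $v_1,v_2,v_3$ in the cokernel. The operator $P(\mathbf p)$ is a $C^1$ function of $\mathbf p$, by (H3). Lyapunov--Schmidt reduction gives a $C^1$ family $\Psi(\mathbf p)\in X_{-t}$, with $\Psi(\mathbf p_0)=\Psi$, that lies in the kernel of $P(\mathbf p)$ whenever this kernel has dimension $m$. So the functions $f_i(\mathbf p)=\ip{v_i,P(\mathbf p)\Psi(\mathbf p)}$ vanish on $Z_{t,m}$ near $\mathbf p_0$. At $\mathbf p_0$,
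\[
d_\phi f_i[\dot\phi]=\delta\int\dot\phi(\delta y)\,g_{v_i,\Psi}(y)\,dy .
\]
By Step 1, the three functions $g_{v_i,\Psi}$ are linearly independent over $\C$ on $\delta^{-1}I$. Their real and imaginary parts therefore span a real space of dimension at least $3$. Hence three of the six functions $\Re f_i$, $\Im f_i$ form a map $f$ into $\R^3$ whose derivative along some three-dimensional subspace $\mathcal X_3\subset\mathcal X$ is invertible near $\mathbf p_0$.

\emph{Step 4: conclusion.} Intersect $f^{-1}(0)$ with a small closed product neighborhood of $\mathbf p_0$ that is compact in $(\delta,E)$. The projection of this set to $\mathcal X$ is closed. By $(*)$ with $d=2$, it meets every translate of $\mathcal X_3$ in a null set, so it is nowhere dense. By separability, countably many such neighborhoods cover $Z_{t,m}$. The union of the projections of all the $Z_{t,m}$ is therefore meagre.
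\end{proof}

\begin{proof}[Proof of Proposition \ref{G}]
Openness follows from compactness of the unit sphere of $\cN$. We prove density in Model M. In Model S one replaces gradients by the functions themselves.

Let $u,v\in\cN$ be nonzero. Since $E_D>0$, unique continuation shows that $\nabla u$ and $\nabla v$ are both nonzero on a dense open set. Choose points $x_i$ in this set with distinct coordinates $y\in(0,\pi)$. Choose admissible $B_i$, supported very near $\pm x_i$ modulo the lattice, with $\overline{\nabla v}\cdot B_i\nabla u\ne0$ at $x_i$. The resulting functions $g_{v,u}$ are nonzero and have disjoint supports in $(0,\pi)$. So the real-linear map $B\mapsto g_{v,u}$ has infinite rank.

The pairs $(u,v)$ of unit vectors form a compact manifold of dimension $d=4N-2$. By compactness, there is a finite-dimensional space $\mathcal B$ of admissible matrices on which the rank exceeds $d$ for every pair. Apply $(*)$ locally in $(u,v)$, to $d+1$ real linear functionals of $g_{v,u}$. It shows that, for any admissible $B_0$, condition (G) holds at almost every point of $B_0+\mathcal B$.
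\end{proof}

\section{Radiation rates}\label{secC}

To show that our bound on the width is sharp, we use the walls
\[
\eta_a(\zeta)=\frac{\sinh\zeta}{\sqrt{\sinh^2\zeta+\sin^2a}},\qquad 0<a<\frac\pi2 .
\]
They are analytic of width $a$, with inverse square root singularities at $\pm ia$. For $z_0=0$ let $\Phi_\star=\alpha_\star(0)\cdot\Phi$, and define
\[
\hat g_j=\frac1{2\pi}\int_0^{2\pi}e^{i\lambda_jy}g_{\Phi^j,\Phi_\star}(y)\,dy,\qquad \varrho=(\sec a+\tan a)^{|\vartheta|/\upsilon}.
\]

\begin{theorem}\label{thmC}
Assume {\rm(H1)--(H3)}, and suppose that the fold is regular.
\begin{enumerate}
\item There is $r>0$ such that, for small $\delta$, $R(E)$ continues meromorphically to the disc $|E-E_D-\delta z_0|<r\delta$. It has exactly one pole $E^\delta$ there, and this pole is simple. The resonant state $\Psi$ is unique up to a scalar. Suitably normalized, it differs from $\alpha_\star(\delta y)\cdot\Phi$ by $O(\delta e^{\kappa h|n|})$ in $H^1$ of cell $n$.
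\item If $\eta$ is analytic of width $a$, then for every $a'<a$,
\[
0\le-\Im E^\delta\le C_{a'}\,e^{-2a'\lambda_*/\delta}.
\]
\item If $\eta=\eta_a$, $z_0=0$ and $\lambda_*<\frac12$, then
\[
-\Im E^\delta=(\Gamma+o(1))\,\delta^2e^{-2a\lambda_*/\delta},\qquad
\Gamma=\frac{\pi\varrho^2\tan a}{\lambda_*}\sum_{|\lambda_j|=\lambda_*}\frac{|\hat g_j|^2}{|v_j|}.
\]
\end{enumerate}
\end{theorem}

\begin{proposition}\label{positive}
Fix $\cL$ and the edge as in part {\rm(3)}. For an open dense set of $\cW$ satisfying {\rm(H2)}, we have $\Gamma>0$ for at least one of $\cW$ and $-\cW$. Hence the exponent in part {\rm(2)} cannot be improved.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmC}]
We shift the wall and take $q(y)=\delta\eta(\zeta_0+\delta y)$, with $|\Re\zeta_0|\le2h$ and $|\Im\zeta_0|\le a'$. For part (1) we take $\zeta_0=0$ and $\nu=\delta$. For part (2) we take a fixed $a'<a$ and $\nu=\delta$. For part (3) we take $a'=a-\delta$ and $\nu=\delta^{1/2}$. In every case
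\begin{equation}\label{q}
\begin{gathered}
|q(y)\mp\delta|\le Ce^{-\gamma\delta|y|}(\delta+\nu\ip y^{-1/2})\quad(\pm y\ge0),\\
|q'(y)|\le Ce^{-\gamma\delta|y|}(\delta^2+\nu\ip y^{-3/2}).
\end{gathered}
\end{equation}

\emph{Step 1: normal form.} Let $E=E_D+\delta z$. By \eqref{lip} and \eqref{q},
\begin{equation}\label{slow}
|M_{n+1}-M_n|+|M_n-M[q(2\pi n),E]|\le Ce^{-\gamma h|n|}d_n,\qquad |M_n-M^0|^2\le Cd_n .
\end{equation}
The eigenvalues $1,\omega_1,\dots,\omega_J$ of $M^0$ are distinct and semisimple. So there is a holomorphic matrix function $O(M)$ near $M^0$, with $O(M^0)=I$, such that $O(M)^{-1}MO(M)$ is block diagonal. Its blocks agree with the diagonal blocks of $M$ up to terms of size $|M-M^0|^2$.

Put $O_n=O(M_n)$ and $\sbb_n=O_n^{-1}\sa_n$. Then \eqref{rec} takes the form \eqref{sys}, with $\mathcal K_n=(O_{n+1}^{-1}-O_n^{-1})M_nO_n$. The bounds \eqref{syshyp} follow from \eqref{slow}, Proposition \ref{first}, and the expansion $U_n=I+h\Lambda(\eta(\zeta_n),z)+O(d_n)$. So Lemma \ref{env} applies.

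\emph{Step 2: proof of (1).} If $\Im z>r/2$, each channel is damped toward its outgoing end, so outgoing sequences are square summable. The outgoing solution with a given jump therefore computes $\Pi$. By Lemma \ref{env} and \eqref{res}, $R$ continues to the disc with at most one pole. This pole is simple, and the range of its residue is spanned by the outgoing solution. By Theorem \ref{thmA} the pole is present. The estimate on $\Psi$ follows from Lemma \ref{env} and Proposition \ref{transfer}.

\emph{Step 3: the outgoing amplitudes.} Let $z(\zeta_0)$ and $\sbb(\zeta_0)$ be given by Lemma \ref{env}. Normalize $\sbb$ by
\[
h\sum_n\overline{\alpha_\star(\bar\zeta_n)}\cdot\alpha_n=1 .
\]
By Cauchy's theorem $\int\overline{\alpha_\star(\bar\zeta)}\cdot\alpha_\star(\zeta)\,d\zeta=1$ on every horizontal line, so this changes the normalization of the lemma by a factor $1+O(\nu)$. Now $z$ and $\sbb$ are holomorphic in $\zeta_0$, and by uniqueness
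\[
z(\zeta_0+h)=z(\zeta_0),\qquad \sbb_n(\zeta_0+h)=\sbb_{n+1}(\zeta_0).
\]

Let $\mu_j=e^{2\pi i\ell_j}$ be the limit of $\mu_{j,n}$ at the outgoing end, where $\ell_j=\lambda_j+\delta z/v_j+O(\delta^2)$. For constant $q$, the eigenvalue of $M[q,E]$ near $\omega_j$ has $q$-derivative $O(|Q|)$, by Proposition \ref{first}. With \eqref{q} and \eqref{slow}, this gives $|\mu_{j,n}-\mu_j|\le Ce^{-\gamma h|n|}d_n$ on the outgoing half line. Summing the recursion, we find numbers $c_j(\zeta_0)=O(\nu)$ such that
\begin{equation}\label{amp}
\xi_n^j=O\big(e^{-\kappa h|n|}(\delta+\nu\ip n^{-1/2})\big)+\begin{cases}c_j\mu_j^n&\text{on the outgoing half line,}\\0&\text{on the incoming half line.}\end{cases}
\end{equation}
The $c_j$ are holomorphic, and $c_j(\zeta_0+h)=\mu_jc_j(\zeta_0)$. So $c_je^{-i\ell_j\zeta_0/\delta}$ is $h$-periodic, with Fourier coefficients
\begin{equation}\label{fourier}
C_{j,m}=\frac1h\int_{i\tau_0}^{i\tau_0+h}c_j(\zeta)\,e^{-i(\ell_j(\zeta)+m)\zeta/\delta}\,d\zeta,\qquad |\tau_0|\le a' .
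\end{equation}
Take $\tau_0=\pm a'$ and use $\ell_j-\lambda_j=O(\delta)$. This gives
\begin{equation}\label{small}
|C_{j,m}|\le C\nu\,e^{-a'|\lambda_j+m|/\delta},\qquad c_j(0)=\sum_mC_{j,m}=O(\nu e^{-a'|\lambda_j|/\delta}).
\end{equation}

\emph{Step 4: proof of (2).} Let $\zeta_0=0$ and $n_1=\lceil\delta^{-3}\rceil$. For real $E$, the simple eigenvalue $\mu_j$ is unimodular, by the symmetry $\mu\mapsto1/\bar\mu$. At the resonance, therefore, $|\mu_j|=1+O(|\Im E^\delta|)$, and $|\mu_j|^{n_1}\to1$ by Theorem \ref{thmA}.

Apply \eqref{balance} between $-n_1$ and $n_1$. By Lemma \ref{env}, \eqref{amp} and \eqref{small}, we have $\int\theta|\Psi|^2=\delta^{-1}(1+o(1))$. At $n=\pm n_1$ only the channels with $\pm v_j>0$ are present, up to $O(e^{-c/\delta^2})$. On their span the flux is the definite form $\operatorname{diag}(v_j)+O(\delta)$. Hence
\begin{equation}\label{width}
-\Im E^\delta=\frac\delta2(1+o(1))\sum_j|v_j|\,|c_j(0)|^2+O(e^{-c/\delta^2}).
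\end{equation}
With \eqref{small}, this proves (2).

\emph{Step 5: proof of (3).} Since $\lambda_*<\frac12$, only the coefficients $C_{j,0}$ with $|\lambda_j|=\lambda_*$ contribute at leading order. Let $\lambda_j=-\lambda_*$. The other sign is treated in the same way near $-ia$. Put $\zeta_0=ia+\delta\tau$, with $\Im\tau=-1$ and $0\le\Re\tau\le2\pi$. On bounded intervals of $y$,
\[
q(y)=\delta^{1/2}k(\tau+y)+O(\delta^{3/2}),\qquad k(\tau)=i\big(\tfrac12\tan a\big)^{1/2}(i\tau)^{-1/2}.
\]
We have $\int_0^{ia}\eta_a=-\log(\sec a+\tan a)$, so \eqref{zero} gives $\alpha_\star(ia)=\varrho\,\alpha_\star(0)$. Thus the solution $\Psi$ that corresponds to $\sbb$ tends to $\varrho\Phi_\star$ in $H^1_{\rm loc}$.

Fix $n\ge1$ and let $\theta=\chi_{-n}-\chi_n$. Green's identity \eqref{green} for $P_0$ gives
\[
(\cF_n-\cF_{-n})(\Phi^j,\Psi)=-i\ip{\theta\Phi^j,Q\Psi}.
\]
In the next estimates, $O$ is uniform in $n$, and $o$ refers to $\delta\to0$ with $n$ fixed. By \eqref{lip} and \eqref{q},
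\[
\cF_{\pm n}(\Phi^j,\Psi)=v_j\,\omega_j^{\mp n}\xi^j_{\pm n}+O(\delta+\delta^{1/2}n^{-1/2}).
\]
So by \eqref{amp}, the left side of Green's identity is $|v_j|c_j+O(\delta^{1/2}n^{-1/2})+o(\delta^{1/2})$. With $g=g_{\Phi^j,\Phi_\star}$, the right side is
\[
-i\delta^{1/2}\varrho\int\theta(y)\,k(\tau+y)\,g(y)\,dy+O(\delta^{1/2}n^{-1/2})+o(\delta^{1/2}),
\]
where the $O$ term comes from $\theta'$. The function $e^{i\lambda_jy}g(y)$ is $2\pi$-periodic and $\lambda_j\notin\Z$, so $g$ has a bounded primitive. The integral therefore converges as $n\to\infty$, uniformly in $\tau$. Letting $\delta\to0$ and then $n\to\infty$, we get, uniformly in $\tau$,
\[
\delta^{-1/2}c_j\longrightarrow-\frac{i\varrho}{|v_j|}\int_\R k(\tau+y)\,g(y)\,dy .
\]

Insert this in \eqref{fourier}. Here $z=O(\delta^{1/2})$, so $e^{-i\ell_j\zeta_0/\delta}=e^{-a\lambda_*/\delta}e^{-i\lambda_j\tau}(1+o(1))$. After the substitution $\tau'=\tau+y$, the average over $\Re\tau$ replaces $e^{i\lambda_jy}g(y)$ by its mean $\hat g_j$. By Laplace inversion,
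\[
\int_{\Im\tau'=-1}(i\tau')^{-1/2}e^{i\lambda_*\tau'}d\tau'=2\sqrt{\pi/\lambda_*}.
\]
Therefore
\[
|C_{j,0}|=\delta^{1/2}e^{-a\lambda_*/\delta}\Big(\frac{\varrho|\hat g_j|}{|v_j|}\sqrt{\frac{2\pi\tan a}{\lambda_*}}+o(1)\Big).
\]
Now \eqref{small} and \eqref{width} give (3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{positive}]
We treat Model M. In Model S one again replaces gradients by functions. Fix $j$ with $|\lambda_j|=\lambda_*$. Up to a scalar, $\Phi_\star$ is one of $\Phi^\pm=(\Phi_1\pm i\Phi_2)/\sqrt2$, according to the sign of $\vartheta$. Change phases so that $\Phi^\pm$ and $\Phi^j$ are $\PC$-invariant. It suffices to show that the two linear functionals $B\mapsto\hat g_j^\pm$, defined with $\Phi^\pm$ in place of $\Phi_\star$, are not both zero.

Suppose that they are. Testing with $B$ concentrated near $\pm x$ shows that $e^{i\lambda_jy}\overline{\nabla\Phi^j}\cdot B_0\nabla\Phi^\pm$ is real at $x$ for every Hermitian matrix $B_0$. So on the dense set where $\nabla\Phi^j\neq0$, both $\nabla\Phi^+$ and $\nabla\Phi^-$ are real multiples of $e^{-i\lambda_jy}\nabla\Phi^j$. Then $\ip{\Phi^+,\cW[1]\Phi^-}_\cell$ is real. It is also imaginary, by \eqref{odd}. But its modulus is $|\vartheta|$, which contradicts (H2).
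\end{proof}

\appendix
\section{Low-contrast media with a regular fold}\label{app}

Consider the zigzag edge and a medium of small contrast $\epsilon$. In Model M let $A=I+\epsilon A^{(1)}$, and let $\epsilon'$ be $\epsilon$ times the non-degeneracy coefficient $\bK^TA^{(1)}_{0,-1}R\bK$ of \cite[\S4.2]{LWZ}. In Model S let the potential be $\epsilon V$, and let $\epsilon'=\epsilon V_{1,1}$ as in \cite{FLW}. Assume that $\epsilon'<0$.

The free bands meet the level $|\bK|^2$ only at $\lambda=0$, where there are three plane waves. Schur reduction of the fiber of $\cL-E_D$ to these waves gives a matrix that is holomorphic in $\lambda$ and Hermitian for real $\lambda$. With $\mathbf 1=(1,1,1)^T$, it equals
\[
3|\bK|^2\operatorname{diag}(\lambda^2-\lambda,\ \lambda^2+\lambda,\ \lambda^2)+\epsilon'\,\mathbf 1\mathbf 1^T+O(|\epsilon\lambda|+\epsilon^2).
\]
It is invertible for $C|\epsilon|^{1/2}\le|\lambda|\le c$. For $|\lambda|\le C|\epsilon|^{1/2}$ its determinant is
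\[
-9|\bK|^4\lambda^2\big(3|\bK|^2\lambda^2+\epsilon'\big)+O(|\epsilon|^{5/2}).
\]
The Dirac point accounts for a double zero at $\lambda=0$. By Rouch\'e's theorem there are exactly two more zeros. They are simple and real, and close to $\pm(|\epsilon'|/3|\bK|^2)^{1/2}$. So the fold is regular with $\lambda_*<\frac12$, and Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} all apply.

\end{document}
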